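\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Dd}{\mathcal D}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\pref}{\mathsf{pref}}
\newcommand{\hgt}{\mathsf{ht}}
\DeclareMathOperator{\spn}{span}

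\title[Joint realization of entropy]{Joint realization of entropy in quotients of $\SL_2(\Z)$ and free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which entropies several finitely supported symmetric random walks on a virtually free group can have on a common quotient. Walks with equivalent harmonic measures have proportional entropies on every quotient. For walks with pairwise singular harmonic measures, all values below the maximal ones can be prescribed independently.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Normal subgroups and entropy}

A random walk on a group can be observed in any quotient. Its asymptotic entropy there measures how much of the behavior at infinity the quotient retains. For $\SL_n(\Z)$ with $n\ge3$, the Normal Subgroup Theorem \cite{Mar} leaves only two possible values. Ron-George and Yadin \cite{RGY} call the set of values the \emph{normal spectrum}. They conjectured that for a virtually free group, such as $\SL_2(\Z)$, it is a whole interval.

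They proved the corresponding statement for ergodic invariant random subgroups, extending \cite{Bow,HY}; see also \cite{BZ23}. For normal subgroups of a free group, Tamuz and Zheng \cite{TZ} showed that only the maximum of the spectrum can be isolated, and Kassabov and Pak \cite{KP} found continuum many values.

\subsection{Several random walks}

By a \textbf{walk} on $G$ we mean a finitely supported symmetric probability measure whose support generates $G$. We write $h(G/N,\mu)$ for the entropy of the walk $\mu$ in the quotient $G/N$. It vanishes exactly when the projected walk is \emph{Liouville}, that is, has no non-constant bounded harmonic functions \cite{Der,KV}.

An older question asks how much of the entropy belongs to the group and how much to the walk. Its best known form is the \emph{stability problem}: can one walk on a group be Liouville while another is not? See \cite{EF,Gou} for its history. Instability is known for non-transitive graphs \cite{Lyo,Ben} and for infinitely supported measures (see \eg{} \cite{FF}). Hermon and Kozma \cite{HK} proved an analogue for mixing times of Cayley graphs of unbounded degree.

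Both questions concern the following set.

\begin{definition}
The \textbf{joint normal spectrum} of walks $\mu_1,\dots,\mu_n$ on $G$ is
$$\Nn(G;\mu_1,\dots,\mu_n)=\big\{\big(h(G/N,\mu_1),\dots,h(G/N,\mu_n)\big)\ :\ N\lhd G\big\}.$$
\end{definition}

We compute it for virtually free groups. A walk on such a group converges to the boundary, and the law of the limit is its \emph{harmonic measure}. Two walks are called \textbf{singular} if their harmonic measures are mutually singular. Otherwise, by ergodicity, the two measures are equivalent.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group with a non-abelian free subgroup of finite index. Let $\mu_1,\dots,\mu_n$ be walks on $G$, and put $h_i=h(G,\mu_i)$.
\begin{enumerate}
\item If $\mu_i,\mu_j$ are not singular, then $h(G/N,\mu_i)/h_i=h(G/N,\mu_j)/h_j$ for all $N\lhd G$.
\item If the walks are pairwise singular, then
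$$\Nn(G;\mu_1,\dots,\mu_n)=\big([0,h_1)\times\dots\times[0,h_n)\big)\cup\{(h_1,\dots,h_n)\}.$$
\end{enumerate}
\end{theorem}

The two parts together describe the spectrum of every finite family of walks. They say that the entropies of quotients remember the class of the harmonic measure and, up to a scalar, nothing else. The case $n=1$ is the conjecture of \cite{RGY}. The case $n=2$ tells us exactly which pairs of walks give counterexamples to stability.

\begin{corollary}\label{cor:liouville}
Two walks on $G$ are Liouville on the same quotients if and only if their harmonic measures are equivalent. If they are singular, then one of them can be made Liouville while the other keeps any prescribed proportion, less than $1$, of its entropy.
\end{corollary}

No special choice of generators is needed, and one Nielsen move is enough.

\begin{corollary}\label{cor:nielsen}
There is a group generated by two elements $a,b$ whose Cayley graph is Liouville for the generators $a,b$ and not Liouville for the generators $a,ab$. Both graphs are $4$-regular.
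\end{corollary}

Our quotients are built from extensions of a Liouville group by a vector space over $\mathbb F_2$, in which the walk writes down its geodesic. The vectors used for writing pass through infinitely many finite representations, which we call \emph{valves}. In a valve, one walk moves a vector to almost linearly independent positions, while another walk keeps it in a small subspace. The difference comes from a product of matrices. For the first walk the factors are in general position and their effects add linearly. For the second they commute and their effects add diffusively. We then show that any two singular walks can be made to drive a valve in these two ways.

\begin{remark}
Several ingredients have precedents. Telling two walks apart by the statistics of their paths in a tree goes back to T.~Lyons and Benjamini \cite{Lyo,Ben}. Placing group elements at sparse positions of a line comes from \cite{NN}, and is used for random walks in \cite{BZ21}. Entropy is compared with the dimension of a span in \cite{EF}. Diagonal products are the tool of \cite{TZ,KP}, and glued Schreier graphs and prefixes are those of \cite{Bow,HY,RGY}. Lemma~\ref{lem:separate} is modeled on Douglas' formula for the energy of a harmonic function.
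\end{remark}

\begin{remark}
We treat only finitely supported walks. The theorems of \cite{RGY} on invariant random subgroups allow a finite second moment, and we do not prove Theorem~\ref{thm:main} in that generality.
\end{remark}

\section{Notation and precise statement of results}

\subsection{Random walks and entropy}

From now on $G$ is as in Theorem~\ref{thm:main}, and $F\le G$ is a free subgroup of finite index with basis $\Ss$, $|\Ss|\ge2$. For a walk $\mu$, let $X_t$ be the product of $t$ independent elements with law $\mu$. Shannon entropy and mutual information are denoted by $H$ and $I$. For $N\lhd G$,
$$h(G/N,\mu)=\lim_t \tfrac1tH(NX_t)=\inf_t\tfrac1tH(NX_t).$$
It follows that
\begin{equation}\label{eq:sub}
h(G/N_1,\mu)\le h(G/(N_1\cap N_2),\mu)\le h(G/N_1,\mu)+h(G/N_2,\mu).
\end{equation}
If $N_k$ increases to $N$, then $H(N_kX_t)$ decreases to $H(NX_t)$ for each $t$. Exchanging the two infima gives
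\begin{equation}\label{eq:union}
h(G/N,\mu)=\lim_k h(G/N_k,\mu).
\end{equation}
We also use Shannon's theorem \cite{Der,KV}: if $p_t$ is the law of $NX_t$, then $-\frac1t\log p_t(NX_t)\to h(G/N,\mu)$ almost surely.

\subsection{The boundary}

Fix representatives $\Tt\ni1$ for the cosets $Fg$, and write $g=\varphi(g)\hat g$ with $\varphi(g)\in F$, $\hat g\in\Tt$. Let $\partial F$ be the space of infinite reduced words. The first $r$ letters of a word are denoted by $\pref_r$. The following facts are classical; see \cite{Kai,KV}.
\begin{enumerate}
\item[(B1)] Almost surely $\varphi(X_t)$ converges to a point $X_\infty\in\partial F$. There is $\ell_\mu>0$ such that $\varphi(X_t)$ is a.s.\ at distance $o(t)$ from $\pref_{\lfloor \ell_\mu t\rfloor}(X_\infty)$.
\item[(B2)] The law $\nu_\mu$ of $X_\infty$ has full support and no atoms. For $g\in G$, the law $\nu_{\mu,g}$ of $\lim\varphi(gX_t)$ is equivalent to $\nu_\mu$.
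\item[(B3)] $(\partial F,\nu_\mu)$ is the Poisson boundary. Hence $h(G,\mu)>0$, and $I(X_t;\pref_rX_\infty)\to t\,h(G,\mu)$ as $r\to\infty$. Moreover, $h(G/N,\mu)=h(G,\mu)$ only if $N$ acts trivially on $(\partial F,\nu_\mu)$.
\end{enumerate}

\begin{proposition}\label{prop:rigid}
If $\mu,\mu'$ are not singular, then $h(G/N,\mu)/\ell_\mu=h(G/N,\mu')/\ell_{\mu'}$ for all $N\lhd G$.
\end{proposition}

\begin{proof}
Put $h=h(G/N,\mu)$ and fix $\eps>0$. By Shannon's theorem there are sets $A_t\subset G/N$ with $|A_t|\le e^{(h+\eps)t}$ such that a.s.\ $NX_t\in A_t$ for large $t$. By (B1), for $\nu_\mu$-almost every $\xi$ the image of $\pref_{\lfloor\ell_\mu t\rfloor}(\xi)$ is at distance $o(t)$ from $A_t$.

These points $\xi$ form a set of positive $\nu_{\mu'}$-measure. So with positive probability, the $\mu'$-walk at time $\lfloor t\ell_\mu/\ell_{\mu'}\rfloor$ lies in the $\eps t$-neighborhood of $A_t$ for all large $t$. That neighborhood has at most $e^{(h+C\eps)t}$ points. Shannon's theorem for $\mu'$ gives $h(G/N,\mu')\ell_\mu/\ell_{\mu'}\le h+C\eps$. Let $\eps\to0$ and exchange the two walks.
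\end{proof}

\subsection{Selective quotients}

Most of the paper is devoted to the following statement.

\begin{theorem}\label{thm:select}
Let $\mu$ be a walk on $G$, and let $\Mm$ be a finite set of walks, each singular to $\mu$. For every $0\le h_*<h(G,\mu)$ there is $N\lhd G$ such that
$$h(G/N,\mu)=h_*\qquad\text{and}\qquad h(G/N,\mu')=0\quad\text{for all }\mu'\in\Mm .$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (1), divide the identity of Proposition~\ref{prop:rigid} by its case $N=\{1\}$.

For (2), let $t_i\in[0,h_i)$. Theorem~\ref{thm:select} gives $N_i$ for which $\mu_i$ has entropy $t_i$ and the other walks have entropy $0$. By \eqref{eq:sub}, $\bigcap_iN_i$ realizes $(t_1,\dots,t_n)$.

Conversely, a finite $N$ realizes $(h_1,\dots,h_n)$. An infinite $N$ contains a non-trivial element of $F$, which fixes only two points of $\partial F$. By (B2) and (B3), $h(G/N,\mu_i)<h_i$ for every $i$.
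\end{proof}

Corollary~\ref{cor:liouville} is immediate.

\begin{proof}[Proof of Corollary \ref{cor:nielsen}]
Let $G$ be free on $a,b$, and put $c=ab$. For the simple random walk on the basis $a,b$, the letters $b^{\pm1}$ have frequency $1/2$ in $X_\infty$. For the basis $a,c$, the limit is a uniformly random reduced word in $a,c$. When it is rewritten in $a,b$, the only cancellations occur in the pairs $a^{-1}c$ and $c^{-1}a$, each of frequency $1/12$. Per original letter we get $1/2$ letters $b^{\pm1}$ and $2/3$ letters $a^{\pm1}$, so $b^{\pm1}$ has frequency $3/7$. Thus the two walks are singular and Theorem~\ref{thm:select} applies. To make the Cayley graphs $4$-regular, intersect $N$ with a suitable normal subgroup of finite index. By \eqref{eq:sub} this changes no entropy.
\end{proof}

\section{Schreier graphs and selective quotients}

Here we prove Theorem~\ref{thm:select}, apart from Lemma~\ref{lem:valve}, which is proved in Section~\ref{sec:valve}. We use electrical networks as in \cite[Chapter 2]{LP}.

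\subsection{Lines}

A right $F$-set $Y$ is a Schreier graph, with an edge $(y,s)$ from $y$ to $ys$ for each $s\in\Ss$. It induces the $G$-set $\tilde Y=Y\times\Tt$, where
$$(y,\tau)g=\big(y\varphi(\tau g),\widehat{\tau g}\big).$$
We identify $y$ with $(y,1)$. We say that this move \emph{traces} the path in $Y$ that starts at $y$ and reads $\varphi(\tau g)$. The steps of a walk trace paths of bounded length. Conversely, each edge of $Y$ is traced, up to backtracking, by boundedly many steps. The energy of a function on a $G$-set is
$$\En_\mu(f)=\tfrac12\sum_{x,g}\mu(g)|f(xg)-f(x)|^2 .$$

\begin{definition}
A \textbf{line} is an $F$-set $L=\ker\chi\backslash F$, where $\chi$ is a homomorphism from a finite index subgroup of $F$ onto $\Z$. The group $\Z$ acts freely on $L$ and on $\tilde L$, commuting with $F$ and $G$, with finitely many orbits. We write this action as $x\mapsto x+p$, and fix a \textbf{height} function on $L$ with $\hgt(x+p)=\hgt(x)+p$. The \textbf{conductance} $c_\mu(L)>0$ is the least energy per period of a function $\eta:\tilde L\to\R$ with $\eta(x+1)=\eta(x)+1$.
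\end{definition}

The minimizer $\eta$ is harmonic, and it differs from the height by a bounded amount. This has two standard consequences.
\begin{enumerate}
\item[(L1)] Restrict $\tilde L$ to the heights within a large constant of $[\hgt(x),\hgt(x)+p]$. The effective conductance between $x$ and $x+p$ is then $(c_\mu(L)+o(1))/p$. Up to the same error, this is the energy of a function that equals $0$ below $x$ and $1$ above $x+p$. (Truncate $\eta/p$ for the upper bound, and use the flow $\nabla\eta$ in Thomson's principle for the lower bound.)
\item[(L2)] For large $R$, the height changes by more than $R$ within $n$ steps with probability at most $Cn/R^2$. From a bounded height, the walk climbs to height $p$ before coming back with probability at most $C/p$. (The function $\eta$ gives a martingale.)
\end{enumerate}

\begin{lemma}\label{lem:separate}
If $\mu,\mu'$ are singular, there are lines $L,L'$ with $c_\mu(L')/c_\mu(L)\ne c_{\mu'}(L')/c_{\mu'}(L)$.
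\end{lemma}

\begin{proof}
Suppose instead that $c_{\mu'}=\kappa c_\mu$ on all lines. Call $f:F\to\Z$ \emph{simple} if it changes along only finitely many edges of the Cayley tree. Such an $f$ extends to $\partial F$, and we view it on $G$ as $f\circ\varphi$. Since $G$ is non-amenable, there is a unique $u_f\in f+\ell^2(G)$ of least $\mu$-energy. It is harmonic and $u_f-f$ vanishes at infinity, so $u_f(g)=\int f\,d\nu_{\mu,g}$. Define $u'_f$ in the same way for $\mu'$. We first show that
\begin{equation}\label{eq:prop}
\En_{\mu'}(u'_f)=\kappa\,\En_\mu(u_f).
\end{equation}

Choose finite index subgroups $F_k\lhd F$ such that the Cayley graphs of $F/F_k$ are expanders with girth tending to infinity. For instance, embed $F$ in $\SL_2(\Z)$ with finite index and use Selberg's theorem on congruence quotients \cite{Lub}. Put
$$f_k(g)=\sum_{x\in F_k}\big(f(xg)-f(x)\big).$$
This is a finite sum, and $f_k(xg)=f_k(x)+f_k(g)$ for $x\in F_k$. Let $c^k_\mu$ be the least energy of $f_k+\psi$ per fundamental domain of $F_k$, over functions $\psi$ on $F_k\backslash G$. If $f_k|_{F_k}=0$ then $c_\mu^k=0$. Otherwise $f_k|_{F_k}=j\chi$ with $\chi$ onto $\Z$, and $c^k_\mu$ is $j^2$ times the conductance of the line of $\chi$. In both cases $c^k_{\mu'}=\kappa c^k_\mu$.

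Finitely supported test functions show that $\limsup c^k_\mu\le\En_\mu(u_f)$. Now take minimizers $\psi_k$ of mean zero. They have bounded energy, so by the uniform spectral gap they have bounded $\ell^2$ norm. Lift them to $G$ and pass to a pointwise limit $\psi$. The girth tends to infinity, so Fatou's lemma gives $\psi\in\ell^2(G)$ and $\En_\mu(f+\psi)\le\liminf c^k_\mu$. Thus $c^k_\mu\to\En_\mu(u_f)$. The same holds for $\mu'$, which proves \eqref{eq:prop}.

Fix $f$ to be the indicator of the words with a given first letter. For simple $f'$, the bilinear energy $\En_\mu(u_f,u_{f'})=\En_\mu(f,u_{f'})$ is a fixed finite linear combination of values of $u_{f'}$. By (B2) it equals $\int f'd\Theta$ for a signed measure $\Theta\ll\nu_\mu$. Likewise $\En_{\mu'}(u'_f,u'_{f'})=\int f'd\Theta'$ with $\Theta'\ll\nu_{\mu'}$. Polarizing \eqref{eq:prop} gives $\Theta'=\kappa\Theta$, so singularity forces $\Theta=0$. Then $u_f$ is constant. This is impossible, because $u_f(X_t)\to f(X_\infty)$ and $\nu_\mu$ has full support.
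\end{proof}

\subsection{Gluing lines}

Fix $\mu$ and $\Mm$ as in Theorem~\ref{thm:select}. For each $\mu'\in\Mm$ take lines $L,L'$ from Lemma~\ref{lem:separate}, and form six lines $L_1,\dots,L_6$, where $L_3$ is a copy of $L'$ and the others are copies of $L$. If $\Mm$ is empty, take six copies of any line. Add one further line $L_0$.

Fix distinct $s,s'\in\Ss$. In each of these lines, subdivide an $s$-edge at height $0$ by a new vertex. Join the new vertices in an $s'$-cycle, and give them loops for the remaining generators. We obtain a connected Schreier graph $Y$. The new vertices have height $0$, and we call one of them $o$. All our walks are recurrent on $\tilde Y$.

A line is not a tree, so we may fix in each line an edge $e$ at height $0$ that lies on a simple cycle. The \emph{edge at height $p$} will mean $e+p$.

A \textbf{labeling} assigns an element of a group to each edge of $Y$; an unlabeled edge carries the identity. For $y\in\tilde Y$ and $g\in G$, let $\alpha(y,g)$ be the product of the labels along the traced path, inverted on edges crossed backwards. Then $\alpha(y,gg')=\alpha(y,g)\alpha(yg,g')$, and
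$$N(\alpha)=\{g\in G\ :\ yg=y\text{ and }\alpha(y,g)=1\text{ for all }y\in\tilde Y\}$$
is a normal subgroup. We think of $y\in\tilde Y$ as a \textbf{particle}, with \textbf{position} $yX_t$ and \textbf{state} $\alpha(y,X_t)$. Knowing $N(\alpha)X_t$ is the same as knowing all positions and states.

In the next lemma only edges of the form $e+p$, $p>0$, are labeled, and $C$ depends only on $Y$ and the walks.

\begin{lemma}\label{lem:base}
Let $R\ge C$ and $n\ge2$. Suppose that the labels at heights up to $R/2$ lie in a finite group $A$. Suppose that all other labels are at heights at least $10R$, and at least $10R$ apart on each line. Call a particle \emph{near} if its initial height is in $[-2R,2R]$.

For each of our walks, the following holds up to time $n$ with probability at least $1-Cn/R^2$: near particles cross only labels at heights up to $R/2$, and the paths traced by the other particles avoid $o$. Moreover,
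$$H(N(\alpha)X_n)\le C\big(n^2/R^2+R\log(nR|A|)\big).$$
\end{lemma}

\begin{proof}
On the unglued lines there are finitely many trajectories up to translation. By (L2), with probability at least $1-Cn/R^2$ none of them moves more than $R$ in height. Assume this event.

Away from the new vertices a particle follows a part of one such trajectory. So near particles stay within height $4R$. There are at most $CR$ of them, and each has at most $CR|A|$ possible positions and states.

Any other particle follows its line throughout and meets at most one labeled edge. Its state is a power of that label. All these positions and states are determined by the endpoints of the finitely many trajectories and by their net crossing numbers of the edges $e+p$. These are at most $CR$ integers of size at most $Cn$.

Off the event we use the bound $Cn$ on the entropy.
\end{proof}

\subsection{Delays and valves}

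Let $O\subset\tilde Y$ be a finite set containing $o$, to be specified later. Constants may now depend on $O$. A particle \textbf{records} its state whenever its position is in $O$. Its excursions from $o$ are numbered $0,1,2,\dots$.

Suppose that the labels lie in a finite group $A$. The excursions multiply the state by independent elements with a common symmetric law $\pi$. Position and state together form a reversible chain on $\tilde Y\times A$. By the Dirichlet principle, for any function $f$ on $A$,
\begin{equation}\label{eq:trace}
\tfrac12\sum_{x,x'\in A}\pi(x')|f(xx')-f(x)|^2=\min\{\En_\mu(\Phi)\ :\ \Phi(o,\cdot)=f\}.
\end{equation}

Labels will be placed at multiples of a large number $\Delta$. Since $e$ lies on a cycle, we can then bypass any labeled edge, or go around a loop that picks up just its label.

A \textbf{delay} is the labeling by $D=(\Z/3\Z)^m$ that puts the $i$-th basis element at height $i\Delta$ of $L_0$, for $1\le i\le m$.

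\begin{lemma}\label{lem:delay}
For every $\delta>0$ there is an integer $K$ such that the following holds whenever $\Delta\ge K$ and $3^m\ge K$. With probability at least $1-\delta$, the particle $o$ under the walk $\mu$ does not record the identity during any excursion with number in $[K\Delta,3^m/K]$.
\end{lemma}

\begin{proof}
By (L2), $\pi(1)\ge1-C/\Delta\ge\frac12$, so the Fourier coefficients of $\pi$ are non-negative. Let $\chi$ be a character whose first non-trivial coordinate is $i$. There is a loop of steps at $o$, of length at most $Ci\Delta$, that multiplies the state by the $i$-th basis element and uses each edge boundedly often. Apply Cauchy--Schwarz along its lifts to $\tilde Y\times D$. With \eqref{eq:trace} this gives $1-\hat\pi(\chi)\ge1/(Ci\Delta)$. There are $2\cdot3^{m-i}$ such characters, so
$$\pi^{*j}(1)\le3^{-m}+\sum_{i\ge1}2\cdot3^{-i}e^{-j/(Ci\Delta)} .$$
Suppose that the identity is recorded. With probability at least $1/C$, the particle then goes to $o$ and keeps this state for $\Delta/C$ further excursions. So the probability to be bounded is at most
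$$\frac C\Delta\sum_{K\Delta\le j\le 3^m/K+\Delta}\pi^{*j}(1)\le\frac CK+C\sum_{i\ge1}i\,3^{-i}e^{-K/(Ci)} .$$
This tends to $0$ as $K\to\infty$.
\end{proof}

The main ingredient is a statement about finite groups. Suppose we are given a finite group $\Lambda$, subgroups $H_1,\dots,H_6$, and positive integers $\rho_1,\dots,\rho_6$. For $c\in(0,\infty)^6$, let $Z^c_t$ be the continuous time process on $\Lambda$ that starts at $1$ and, at rate $c_i/\rho_i$, is multiplied on the right by a uniform element of $H_i$.

\begin{lemma}\label{lem:valve}
Let $c,c'\in(0,\infty)^6$ satisfy $c_1=c_2$, $c'_1=c'_2$ and $c_3/c_1\ne c'_3/c'_1$. For every $\delta>0$ there is a positive integer $a$ with the following property. For every $\eps>0$ and every integer $M\ge1$ there are $\Lambda,H_i,\rho_i$ as above, a finite $\mathbb F_2[\Lambda]$-module $W$, a vector $0\ne w\in W$, and an integer $b\ge\max(a,\rho_1,\dots,\rho_6)$ such that
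\begin{enumerate}
\item[(a)] $\Pr\big[w\in\spn\{Z^c_tw:a\le t\le Mb\}\big]<\delta$,
\item[(b)] $\E\dim\spn\{Z^{c'}_tw:0\le t\le b\}<\eps b$.
\end{enumerate}
\end{lemma}

We call these data a \textbf{valve}. Spans and dimensions are over $\mathbb F_2$ unless stated otherwise. To place a valve on six lines $L_1,\dots,L_6$, take a large multiple $P$ of $\Delta$. Put the elements of $H_i$ at the heights $\rho_iP+\Delta,\dots,\rho_iP+|H_i|\Delta$ of $L_i$.

\begin{lemma}\label{lem:place}
Let $\mu_0$ be one of our walks and $c_i=c_{\mu_0}(L_i)$. Fix $0\le t_1<t_2$. Consider the set of states recorded by the particle $o$ during the excursions with numbers in $[t_1P,t_2P]$. As $P\to\infty$, it converges in law to $\{Z^c_t:t_1\le t\le t_2\}$.
\end{lemma}

\begin{proof}
For $f:\Lambda\to\R$, let $f_i$ be its average over right multiplication by $H_i$. We claim that $P$ times the quantity \eqref{eq:trace} converges to
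\begin{equation}\label{eq:form}
\sum_i\frac{c_i}{\rho_i}\,\|f-f_i\|_2^2 .
\end{equation}

For the upper bound, use (L1) to interpolate from $f$ to $f_i$ along $L_i$, between a bounded height and height $\rho_iP$. Take $\Phi=f_i$ further up, and $\Phi=f$ everywhere else. The labeled edges cost nothing, because $f_i$ is $H_i$-invariant.

In particular the minimizer $\Phi$ has energy $O(1/P)$, so its values at bounded distance differ by $o(1)$. Near $o$ it equals $f+o(1)$. At height $\rho_iP$ of $L_i$ it is within $o(1)$ of an $H_i$-invariant function, since each element of $H_i$ is picked up by a loop of bounded length. Applying (L1) to the disjoint unlabeled stretches in between gives the lower bound.

Now \eqref{eq:form} is the Dirichlet form of $Z^c$. Hence for $x\neq1$, $P\pi(x)$ converges to the rate at which $Z^c$ jumps by $x$. So the states at $o$, with time scaled by $P$, converge to $Z^c$.

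A recorded state can differ from the states at both ends of its excursion only if the excursion climbs twice from $O$ to height $P$. By (L2) this has probability $O(P^{-2})$. With high probability it happens in none of the $O(P)$ excursions considered.
\end{proof}

\subsection{The construction}

Fix $\eps>0$. We begin with some choices that concern only $\mu$.
\begin{itemize}
\item Choose $T$ so that the bound of Lemma~\ref{lem:base}, for $n=T$, $R=\lceil T^{2/3}\rceil$ and trivial $A$, is at most $\eps T$.
\item Using (B3), choose $r\geq 1$ with $I(X_T;\pref_rX_\infty)\ge T(h(G,\mu)-\eps)$. Let $B$ be the set of edges in the ball of radius $r$ of the Cayley tree of $F$.
\item Choose $\delta_0\le\frac14$, the reciprocal of an integer, so small that any guess of $\pref_rX_\infty$ with error probability at most $5|B|\delta_0$ leaves conditional entropy at most $\eps$. This is possible by Fano's inequality. Put $\delta_k=2^{-k}\delta_0$.
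\item Let $O$ contain the points $o\gamma^{-1}$ with $\gamma\in F$, $|\gamma|\le r$. Let it also contain every point from which $T$ steps of one of our walks can trace a path through $o$. Let $K_k$ be given by Lemma~\ref{lem:delay} for $\delta_k$.
\item Choose $\Delta_1\ge\max(K_1,10\lceil T^{2/3}\rceil)$ large. We require that no label at height $\Delta_1$ or more can be reached from $O$ by $T$ steps or by a path of length $r$. We also require that a particle starting in $O$ reaches $o$ before any such label, with probability at least $1-\delta_0$.
\item Choose a multiple $t_0$ of $T$ so that each of the following has probability at least $1-\delta_0$: that $\pref_r\varphi(X_{t_0})=\pref_rX_\infty$, and that a given particle starting in $O$ begins its excursion number $K_1\Delta_1$ by time $t_0$.
\item Choose a finite quotient $Q$ of $F$, written $\gamma\mapsto\bar\gamma$, that is injective on a ball containing $B$ and all paths traced from $1$ in $t_0$ steps. Put $V_0=\mathbb F_2[Q\times\Ss]$, with $Q$ acting by left multiplication.
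\end{itemize}

Choose $\mu'_1,\mu'_2,\dots\in\Mm$, each element of $\Mm$ occurring infinitely often. At \textbf{stage} $k\ge1$ we know $\Delta_k$ and $d_k=\dim(V_0\otimes\dots\otimes V_{k-1})$. Let $c,c'$ be the conductances, for $\mu$ and $\mu'_k$, of the six lines belonging to $\mu_k'$. They satisfy the hypothesis of Lemma~\ref{lem:valve}. (If $\Mm$ is empty, let $c'$ be $c$ with its third entry doubled, and ignore all statements about $\mu_k'$.)

Lemma~\ref{lem:valve} with $\delta_k$ gives $a_k$. Apply it with
$$\eps_k=\frac{\delta_k}{3K_ka_kd_k},\qquad M_k=\frac{10K_{k+1}}{\delta_k}$$
to get a valve $(\Lambda_k,W_k,w_k,b_k)$. Place this valve using $\Delta_k$ and a large multiple $P_k$ of $\Delta_k$. Also place a delay $D_k=(\Z/3\Z)^{m_k}$ using $\Delta_k$, where $m_k$ is minimal with $3^{m_k}\ge K_ka_kP_k$. Put
\begin{gather*}
E_k=\mathbb F_2[D_k],\qquad V_k=E_k\otimes W_k,\qquad v_k=1\otimes w_k,\qquad A_k=\prod_{j\le k}(D_j\times\Lambda_j),\\
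R_k=P_kb_k/\delta_k,\qquad n_k=R_kP_kb_k=\delta_kR_k^2,\qquad\Delta_{k+1}=10R_k .
\end{gather*}

Everything else at stage $k$ is fixed before $P_k$, and $m_k=O(\log P_k)$. By Lemma~\ref{lem:place} we can therefore take $P_k$ so large that the following hold. In (P1) and (P2), a \emph{recorded vector} is $xw_k$, where $x$ is the $\Lambda_k$-coordinate of a state recorded by the particle $o$.
\begin{enumerate}
\item[(P1)] For $\mu$, with probability at least $1-\delta_k$, the vector $w_k$ is outside the span of the vectors recorded in the excursions with numbers in $[a_kP_k,M_kb_kP_k]$.
\item[(P2)] For $\mu'_k$, the vectors recorded in the first $b_kP_k$ excursions span a space of expected dimension at most $\eps_kb_k$.
\item[(P3)] All labels of stage $k$ have height at most $R_k/2$, and $\Delta_{k+1}\ge K_{k+1}$.
\item[(P4)] $\log(n_kR_k|A_k||Q|)+(\dim W_k)^2+2d_k\dim W_k\le\delta_kP_k$.
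\end{enumerate}

All stages together give a labeling $\alpha_0$ by the group $\Lambda=\bigcup_kA_k$. The labels of stages after $k$ sit at distinct multiples of $10R_k$ on each line. So Lemma~\ref{lem:base} applies with $R=R_k$ and $A=A_k$.

Let $V_+=\bigotimes_{k\ge1}V_k$ be the direct limit of the finite tensor products under $u\mapsto u\otimes v_{k+1}$. It contains $v=v_1\otimes v_2\otimes\cdots$. Put $V=V_0\otimes V_+$, a module over $Q\times\Lambda$. We now label the edges by elements of $V\rtimes(Q\times\Lambda)$. The edge $(y,s)$ gets $(\bar s,\alpha_0(y,s))$, preceded when $y=o$ by the vector $(1,s)\otimes v$.

Here is what this means for a particle $y\in Y$. Its $V$-coordinate is a sum over the crossings, by the traced path, of the tree edges $(\gamma,\gamma s)$ with $y\gamma=o$. Each such crossing contributes
\begin{equation}\label{eq:write}
(\bar\gamma,s)\otimes\alpha_0(y,\gamma)v .
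\end{equation}
The same holds for a particle $(y,\tau)$, with the path traced by $\varphi(\tau X_t)$.

Finally, decompose each $E_j$ into irreducible summands. They have dimension at most $2$. A \textbf{$k$-cylinder} is a summand of $V$ obtained by replacing each of $E_1,\dots,E_k$ by one of its irreducible summands. For a sum $V'$ of $k$-cylinders, project the labels to $V'\rtimes(Q\times\Lambda)$, and let $N(V')$ be the resulting normal subgroup of $G$. Note that $N(V'\oplus V'')=N(V')\cap N(V'')$.

\subsection{Entropy estimates}

\begin{lemma}\label{lem:upper}
There is $C$, independent of $k$, such that $h(G/N(V),\mu'_k)\le C\delta_k$, and $h(G/N(V'),\mu)\le C\delta_k$ whenever $V'$ is a $k$-cylinder or zero.
\end{lemma}

\begin{proof}
We bound the entropy at time $n_k$, and drop the index $k$ from $n,R,P,b,\delta,W$. By Lemma~\ref{lem:base} and (P4), the positions and the coordinates in $Q\times\Lambda$ have entropy at most $C\delta n$. The complement of the event in that lemma has probability at most $C\delta$, so it contributes at most $C\delta n$.

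On the event, only near particles have a non-zero $V$-coordinate. For a near particle $y$, let $U_y\subset W$ be the span of the vectors $xw_k$, over the $\Lambda_k$-coordinates $x$ of the states it records up to time $n$. Specifying all the $U_y$ costs entropy at most $CR(\dim W)^2\le C\delta n$. By \eqref{eq:write} and the choice of $O$, the $V$-coordinate of $y$ lies in
$$\big(V_0\otimes\dots\otimes V_{k-1}\otimes E_k\big)\otimes U_y\otimes v_{k+1}\otimes v_{k+2}\otimes\cdots .$$

After projection to a $k$-cylinder, this space has dimension at most $2d_k\dim W$. Summing over near particles and using (P4) proves the second assertion.

For the first assertion, the space has dimension $d_k3^{m_k}\dim U_y$, and $d_k3^{m_k}\le\delta P/\eps_k$. Let $\sigma_y$ be the number of visits of $y$ to $o$ up to time $n$. Exactly one particle is at $o$ at each time, so $\sum_y\sigma_y=n+1$.

The expected number of states recorded before the first visit to $o$ is at most $C$. Divide the later excursions into blocks of $bP$. Whether a block begins by time $n$ is known at its start, so the Markov property and (P2) give
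$$\E\dim U_y\le C+\eps_kb\Big(1+\frac{\E\sigma_y}{bP}\Big).$$
Also $\eps_kb\ge1$, since $w_k\neq0$. The remaining entropy is therefore at most
$$\frac{\delta P}{\eps_k}\Big(CR\,\eps_kb+\frac{\eps_k(n+1)}P\Big)\le C\delta n. \qedhere$$
\end{proof}

\begin{lemma}\label{lem:lower}
$h(G/N(V),\mu)\ge h(G,\mu)-3\eps$.
\end{lemma}

\begin{proof}
Write $N=N(V)$ and $N_0=N(\alpha_0)$. For $JT\ge t_0$ consider the data
$$\Xi_J=\big(NX_{JT};\ N_0X_T,N_0X_{2T},\dots,N_0X_{JT}\big).$$
We show that $\Xi_J$ yields a guess of $\pref_rX_\infty$ with error probability at most $5|B|\delta_0$.

Fix an edge $(\gamma,\gamma s)\in B$, and consider the particle $y=o\gamma^{-1}\in O$. From $\Xi_J$ we can read the set
$$\Sigma=\{\alpha_0(y,X_{jT})v\ :\ t_0\le jT\le JT,\ yX_{jT}\in O\}\subset V_+ .$$
We claim that $v\notin\spn\Sigma$ with probability at least $1-4\delta_0$.

Except with probability $2\delta_0$, the particle has trivial $\Lambda$-state at its first visit to $o$, and all of $\Sigma$ is recorded in excursions with numbers at least $K_1\Delta_1$. The intervals
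$$[K_k\Delta_k,\ 3^{m_k}/K_k]\qquad\text{and}\qquad[a_kP_k,\ M_kb_kP_k],\qquad k\ge1,$$
cover $[K_1\Delta_1,\infty)$, because $3^{m_k}/K_k\ge a_kP_k$ and $M_kb_kP_k=K_{k+1}\Delta_{k+1}$. Apply Lemma~\ref{lem:delay} and (P1) at every stage. Except with probability $\sum_{k\geq 1}2\delta_k=2\delta_0$, each factor $E_k$ or $W_k$ has a linear functional that equals $1$ on its distinguished vector and vanishes on the vectors recorded during its interval. The tensor product of these functionals equals $1$ on $v$ and vanishes on $\Sigma$. This proves the claim.

Choose, as a function of $\Sigma$, a functional $\theta$ on $V_+$ with $\theta(v)=1$ and $\theta|_\Sigma=0$, if there is one. Tensor it with the coordinate $(\bar\gamma,s)$ of $V_0$, and apply the result to the $V$-coordinate of $y$ at time $JT$. Consider the terms \eqref{eq:write}.

If a crossing occurs after time $t_0$, then the particle was in $O$, with the same $\Lambda$-state, at the preceding multiple of $T$. So that term is killed by $\theta$. Before time $t_0$, the choice of $Q$ ensures that only crossings of $(\gamma,\gamma s)$ itself have the coordinate $(\bar\gamma,s)$. Each of these contributes $\theta(v)=1$. So we obtain the parity of the number of crossings of this edge up to time $t_0$. It tells us whether the edge lies on the geodesic from $1$ to $\varphi(X_{t_0})$.

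Doing this for all edges of $B$ recovers $\pref_r\varphi(X_{t_0})$, and gives the required guess. By the choice of $r$ and $\delta_0$,
$$I(X_T;\Xi_J)\ge T(h(G,\mu)-\eps)-\eps\qquad\text{whenever }JT\ge t_0 .$$

Now let $g_j=X_{(j-1)T}^{-1}X_{jT}$. Given $g_1,\dots,g_{j-1}$, the data $\Xi_J$ determine the analogous data of the walk with increments $g_j,\dots,g_J$. By the chain rule and independence,
$$H(\Xi_J)\ge\sum_{j=1}^JI(g_j;\Xi_J\mid g_1,\dots,g_{j-1})\ge\sum_{j=1}^JI(X_T;\Xi_{J-j+1}).$$
On the other hand $H(\Xi_J)\le H(NX_{JT})+JH(N_0X_T)$. By Lemma~\ref{lem:base} and the choice of $T$ and $\Delta_1$, we have $H(N_0X_T)\le\eps T$. Divide by $JT$ and let $J\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:select}]
Carry out the construction with $3\eps<h(G,\mu)-h_*$. Each $\mu'\in\Mm$ equals $\mu_k'$ for infinitely many $k$. By Lemma~\ref{lem:upper} it has entropy $0$ on $G/N(V)$, and hence on all quotients of this group.

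By Lemma~\ref{lem:lower}, $\mu$ has entropy at least $h_*$ on $G/N(V)$. Put $V^{(0)}=V$. Given $V^{(k-1)}$, write it as a sum of $k$-cylinders. Let $V^{(k)}$ be a minimal subsum with $h(G/N(V^{(k)}),\mu)\ge h_*$. Either this subsum is empty, or removing one cylinder brings the entropy below $h_*$. In both cases \eqref{eq:sub} and Lemma~\ref{lem:upper} give
$$h_*\le h(G/N(V^{(k)}),\mu)\le h_*+C\delta_k .$$
The subgroups $N(V^{(k)})$ increase and contain $N(V)$. By \eqref{eq:union}, their union is the required $N$.
\end{proof}

\section{Proof of Lemma \ref{lem:valve}}\label{sec:valve}

We will take
$$\rho_4=1,\qquad\rho_1=\rho_2=\rho_3=\rho,\qquad\rho_5=\lambda_2\rho,\qquad\rho_6=\lambda_1\lambda_2\rho,\qquad b=n\rho_6 ,$$
for positive integers $n,\lambda_1,\lambda_2,\rho$ chosen in this order. A jump by a uniform element of $H_i$ has \emph{type} $i$, and jumps of types $5$ and $6$ are \emph{slow}. Let $\gamma_t$ be the product of the jumps of types $1,2,3$ up to time $t$.

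Measure time in units of $\rho_6$. The jumps of types other than $4$ during $[0,Mb]$ then form Poisson processes on $[0,Mn]$, whose rates do not depend on $\rho$. Our first task is to tell $c$ from $c'$ by looking at $\gamma_t$.

\begin{lemma}\label{lem:test}
Given $n,M$ and $\eta>0$, there are $\lambda_1,\lambda_2,J$, a finite group $\Gamma$ with subgroups $H_1,H_2,H_3$, and a set $\Dd\subset\Gamma\setminus\{1\}$, such that each of the following events on $[0,Mb]$ has probability at least $1-\eta$.
\begin{enumerate}
\item For $c$: there are at most $J$ slow jumps, any two jumps of type $6$ are separated by one of type $5$, and $\gamma_t^{-1}\gamma_{t'}\in\Dd$ for all distinct times $t,t'$ of slow jumps.
\item For $c'$: $\gamma_t^{-1}\gamma_{t'}\notin\Dd\cup\{1\}$ for all distinct times $t,t'$ of slow jumps.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\lambda_1$ and then $J$ so that the first two conditions in (1) hold with probability at least $1-\eta/2$. They do not involve $\lambda_2$.

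Consider a long sequence of independent types with probabilities $p_i=c_i/(c_1+c_2+c_3)$. Maximal runs of type $i$ occur with frequency $p_i(1-p_i)$. So the number of runs of type $3$ divided by the number of runs of type $1$ tends to $\vartheta=2x/(1+x)$, where $x=c_3/c_1$. For $c'$ the limit is a different number $\vartheta'$.

As $\lambda_2\to\infty$, the number of jumps of types $1,2,3$ between any two slow jumps tends to infinity in probability. Fix $\lambda_2$ so large that, with high probability, the ratio between any two slow jumps is defined and is strictly closer to its own limit than to the other one. Choose $l_0$ so that, with high probability, there are at most $l_0$ such jumps in total.

Let $H_1,H_2,H_3$ be cyclic groups of large order. The product of the jumps in a run, or in part of a run, is uniform in its subgroup. So with high probability none of the relevant products is trivial. The runs between two slow jumps are then the syllables of a reduced word in $H_1*H_2*H_3$.

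This free product is residually finite. Let $\Gamma$ be a finite quotient that is injective on words of at most $l_0$ syllables, with $l_0\geq 1$. Let $\Dd$ be the image of those words of at most $l_0$ syllables whose ratio is defined and is closer to $\vartheta$ than to $\vartheta'$. The ratio is unchanged by inversion, so both statements follow.
\end{proof}

Let $\kk$ be a finite field of characteristic $2$ and size $q$. Put
$$S=\bigotimes_{y\in\Gamma}\kk^2,\qquad W=\kk[z]/(z^{2J+1}-1)\otimes S ,$$
with tensor products over $\kk$, and identify $S$ with $1\otimes S\subset W$. For a $2\times2$ matrix $x$, let $x_y$ denote its action on the factor $y$. The group $\Gamma$ acts on $W$ by permuting the factors, with $\gamma$ sending the factor $y$ to $\gamma y$. Define
$$\sigma=\begin{pmatrix}0&z\\z^{-1}&0\end{pmatrix},\qquad H_4=\prod_{y\in\Gamma}\GL_2(\kk),\qquad H_5=\GL\Big(\bigotimes_{y\in\Dd}\kk^2\Big),$$
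and let $H_6$ be the group of order two generated by $\sigma$ acting on the factor $1\in\Gamma$. Let $\Lambda\le\GL(W)$ be generated by $H_1,\dots,H_6$, and let $w\in S$ be a non-zero pure tensor. All the subgroups except $H_6$ preserve $S$.

A non-trivial jump of type $6$ is called a \emph{shift}. Let $S_l=Z_tS$, where $t$ is any time at which exactly $l$ shifts have occurred. The vectors $Z_tw$ at these times lie in $S_l$.

Move all jumps of types $1,2,3,4$ to the right end of the product $Z_t$, conjugating the slow jumps on the way. The $l$-th shift, at time $t_l$, becomes
$$s_l=(x_l\sigma x_l^{-1})_{y_l},\qquad y_l=\gamma_{t_l},\quad x_l\in\GL_2(\kk).$$
A jump of type $5$ at time $t$ becomes an invertible operator on the factors in $\gamma_t\Dd$, which we call a \emph{mixer}. Given all jump times and all jumps of the other types, the mixers are independent and uniform. We have
\begin{equation}\label{eq:source}
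S_l=u_0s_1u_1s_2\cdots u_{l-1}s_lS,
\end{equation}
where $u_j$ is the product of the mixers between the shifts $j$ and $j+1$.

\begin{lemma}\label{lem:closed}
On event (2) of Lemma~\ref{lem:test}, if $p$ shifts have occurred, then
$$\dim(S_0+\dots+S_p)\le(1+4\sqrt p)\dim S .$$
\end{lemma}

\begin{proof}
The sites $y_1,\dots,y_p$ are distinct, and no mixer acts on any of them. So the mixers commute with all the $s_l$, and $S_l=s_1\cdots s_lS$.

Let $e_+,e_-$ be the standard basis of $\kk^2$, so that $\sigma e_{\mp}=z^{\pm1}e_\pm$. Use the basis $x_le_\pm$ in the factor $y_l$, and the standard basis in the other factors. This gives a $\kk$-basis $(f_\omega)$ of $S$ indexed by $\omega\in\{\pm1\}^\Gamma$, and
$$S_l=\bigoplus_\omega\kk\,z^{\omega(y_1)+\dots+\omega(y_l)}f_\omega .$$
Thus $\dim(S_0+\dots+S_p)/\dim S$ is at most the average, over $\omega$, of the number of distinct partial sums. This is the expected range of a simple random walk of $p$ steps on $\Z$. By Doob's inequality it is at most $1+4\sqrt p$.
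\end{proof}

\begin{lemma}\label{lem:open}
Suppose that $q$ is large enough in terms of $J,|\Gamma|$ and $\eta$. Given event (1) of Lemma~\ref{lem:test}, the sum of the spaces $S_l$ that occur up to time $Mb$ is direct with probability at least $1-\eta$.
\end{lemma}

\begin{proof}
Condition on everything except the values of the mixers, and let $p\le J$ be the number of shifts. We first find one choice of mixers for which the sum is direct.

Between the shifts $l$ and $l+1$ there is a mixer, and the factors on which it acts include $y_l$ and $y_{l+1}$. Let $\pi_l$ exchange these two factors, and let $\iota=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Give this mixer the value
$$(x_l\iota)_{y_l}\ \pi_l\ (x_{l+1}^{-1})_{y_{l+1}},$$
and make all other mixers trivial. Put $\zeta=\sigma\iota=\operatorname{diag}(z,z^{-1})$. Since $\pi_j\zeta_{y_{j+1}}=\zeta_{y_j}\pi_j$, the product in \eqref{eq:source} telescopes for $l\ge1$ to
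$$(x_1\zeta^l)_{y_1}\ \pi_1\cdots\pi_{l-1}\ (\iota x_l^{-1})_{y_l}.$$
Hence $S_l=(x_1\zeta^l)_{y_1}S\subset z^lS+z^{-l}S$. These spaces, for $0\le l\le J$, are independent.

So some maximal minor of the matrix formed by the bases \eqref{eq:source} of $S_0,\dots,S_p$ is a non-zero polynomial in the entries of the mixers. Its degree is at most $J(J+1)2^{|\Gamma|}$. By the Schwartz--Zippel lemma \cite{Sch}, it vanishes at uniformly random matrices with probability at most its degree divided by $q$. For large $q$ these matrices are all invertible with probability at least $\frac12$. Conditioning on invertibility therefore at most doubles the bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:valve}]
Choose $a$ with $e^{-c_4a}<\delta/4$. Put
$$C_1=1+\frac2{c_6}\sum_ic_i,\qquad\beta=\frac\delta{4C_1}.$$
Given $\eps$ and $M$, choose $n$ with $\frac2\beta\big(2+4\sqrt{c_6'n}\big)<\eps n$. Let $p$ be the number of shifts of $Z^{c'}$ up to time $b$, a Poisson variable of mean $c_6'n/2$. Choose $\eta<\delta/6$ with $\eta\,\E(p+1)^2\le1$, and apply Lemma~\ref{lem:test}.

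Now take $q$ large, as in Lemma~\ref{lem:open}, and choose $\rho$ so that
$$\tfrac12\beta\dim S\le\rho_6\le\beta\dim S .$$
Since $\dim S\to\infty$ with $q$, we can make $\rho$ as large as we wish. We require that $b\ge a$, and that with probability at least $1-\eta$ the process $Z^c$ makes only jumps of type $4$ in a given interval of length $a$.

\emph{Proof of (b).} The span lies in $S_0+\dots+S_p$, whose dimension is always at most $(p+1)\dim S$. Use Lemma~\ref{lem:closed} on event (2), and Cauchy--Schwarz on its complement. The expected dimension is at most
$$\big(2+4\sqrt{c_6'n}\big)\dim S<\eps n\rho_6=\eps b .$$

\emph{Proof of (a).} Write $Z=Z^c$ and $t_*=Mb-a$. The jump laws are symmetric, so by time reversal it suffices to show that
$$\Pr\big[Z_{Mb}w\in\spn\{Z_tw:t\le t_*\}\big]<\delta .$$
Except with probability $2\eta$, the spaces $S_0,\dots,S_l$ that occur up to time $t_*$ form a direct sum. Independently, except with probability $\delta/4+\eta$, the interval $(t_*,Mb]$ contains a jump of type $4$ and no jump of another type. In that case $Z_{Mb}=Z_{t_*}x$, where $x$ is uniform in $H_4$ and independent of the past.

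On these two events $Z_{Mb}w\in S_l$. Since the sum is direct, this vector lies in the span only if it lies in the subspace $U\subset S_l$ spanned by the vectors $Z_tw$, $t\le t_*$, seen since the last shift (or since time $0$).

The orbit $H_4w$ consists of all non-zero pure tensors, so it contains an $\mathbb F_2$-basis of $S$. Each translate of this basis by an element of $H_4$ has at most $\dim U$ members in $Z_{t_*}^{-1}U$. Averaging over the translates gives
$$\Pr\big[Z_{t_*}xw\in U\ \big|\ (Z_t)_{t\le t_*}\big]\le\frac{\dim U}{\dim S}.$$
The time since the last shift has mean at most $2\rho_6/c_6$. It is independent of the jumps of types $1,\dots,5$, whose total rate is at most $\sum_ic_i$. Hence $\E\dim U\le C_1\rho_6\le\frac\delta4\dim S$. The total probability is less than $\delta/2+3\eta<\delta$.
\end{proof}

\end{document}
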